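\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conditionA}{A\kern-0.1mm}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\geq{\geqslant}
\def\leq{\leqslant}
\newcommand\ee{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\PP{\mathbb P}
\newcommand\XX{\mathcal X}
\newcommand\UU{\mathcal U}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A zero-one law and strong extremality]
{A zero-one law for analytic sets \\ and strong extremality of self-affine \\ and non-conformal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

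\begin{abstract}
We establish a zero-one law on analytic sets for measures generated by real analytic iterated function systems, with no conformality or separation assumption. We deduce that such a measure is strongly extremal as soon as it gives no mass to affine hyperplanes, a statement which fails for $C^\infty$ systems. In particular, the conclusion of the Baker--Sprind\v zuk conjecture holds for every self-affine measure not supported by a hyperplane. We also prove it for Furstenberg measures.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and objectives}
Throughout, $d,m\geq1$ are integers, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are the Euclidean scalar product and norm, and $\|\cdot\|$ is the operator norm. We write $\N$ and $\N^*$ for the non-negative and the positive integers. For $q\in\Z^m$ put $\Pi(q)=\prod_j\max(1,|q_j|)$. Given $y\in\R^m$, consider the inequalities
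\begin{align}\label{eq-exponents}
|p+\langle q,y\rangle|\leq |q|^{-mv},\qquad |p+\langle q,y\rangle|\leq \Pi(q)^{-v}
\end{align}
in the unknowns $p\in\Z$ and $q\in\Z^m\setminus\{0\}$. Let $\beta(y)$, respectively $\beta^\times(y)$, be the supremum of those $v$ for which the first, respectively the second, has infinitely many solutions. One always has $1\leq\beta(y)\leq\beta^\times(y)$, with equality for Lebesgue almost every $y$. A measure on $\R^m$ is \emph{extremal} if $\beta=1$ almost everywhere, and \emph{strongly extremal} if $\beta^\times=1$ almost everywhere.

Let $U\subset\R^d$ be open, let $(f_i)_{i\in I}$ be finitely many contractions of $U$ into itself, and let $K\subset U$ be a nonempty compact set with $K=\bigcup_i f_i(K)$. For a word $w=w_1\ldots w_n$ over $I$ we set $|w|=n$, $w^-=w_1\ldots w_{n-1}$ and $f_w=f_{w_1}\circ\cdots\circ f_{w_n}$. The sets $K_w=f_w(K)$ are the \emph{cylinders} of $K$. The first $n$ letters of $\omega\in I^{\N^*}$ form the word $\omega|n$, and $[w]$ is the set of sequences beginning with $w$. Let $\pi(\omega)$ be the common point of the cylinders $K_{\omega|n}$. We study the measures $\nu=\pi_*\PP$, where $\PP$ is a probability on $I^{\N^*}$. When the $f_i$ are invertible affine maps and $\PP$ is a Bernoulli measure with positive weights, $\nu$ is called \emph{self-affine}.

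Kleinbock and Margulis \cite{KM98} proved the conjecture of Baker and Sprind\v zuk that the volume on a connected analytic submanifold of $\R^m$ lying in no hyperplane is strongly extremal. After the work of Weiss \cite{Wei01} on the Cantor set, Kleinbock, Lindenstrauss and Weiss \cite{KLW04} extended this to \emph{friendly} measures. These are doubling, vanish on hyperplanes, and satisfy locally
\begin{align}\label{eq-friendly}
\nu\Big(\Big\{x\in B:\ |\ell(x)|<\ee\sup_{B\cap\supp\nu}|\ell|\Big\}\Big)\leq C\ee^\alpha\nu(B)
\end{align}
for balls $B$ and affine functions $\ell$. Their examples include irreducible self-similar measures under the open set condition, and products of friendly measures. Conformal systems were treated by Urba\'nski \cite{Urb05} and by Das, Fishman, Simmons and Urba\'nski \cite{DFSU18,DFSU21}, who weakened \eqref{eq-friendly} considerably. For self-similar measures even the Khintchine dichotomy is now known, by B\'enard, He and Zhang \cite{BHZ25}; see Shao \cite{Sha26} for images of such measures.

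The non-conformal case is far less understood. A measure on $\R^m$ of exact dimension greater than $m-1$ is strongly extremal \cite{DFSU18}. By Feng \cite{Fen23} this applies to self-affine measures of large dimension. Prohaska, Sert and Shi \cite{PSS23} study approximation on sponges with weights matched to the contraction ratios, and Zhang \cite{Zha26} studies self-affine measures of product type. As far as we know, extremality has remained open even for a general planar self-affine measure of dimension at most one. The obstacle is that the cylinders are long and thin. A small ball cuts across many of them, and the dynamics does not renormalize the ratio in \eqref{eq-friendly}.

Our objective is to settle the question for all real analytic systems, whatever the dimension of the measure and the overlaps of the cylinders. The starting point comes from random matrix products. Let $\mu$ be a probability on $GL(m+1,\R)$ whose support generates a strongly irreducible semigroup containing a proximal matrix. Its stationary measure $\nu_\mu$ on the projective space, the \emph{Furstenberg measure}, vanishes on hyperplanes \cite{Fur73}. Grama, Quint and Xiao \cite{GQX22} proved that every algebraic set has $\nu_\mu$-measure $0$ or $1$. Their argument, which builds on \cite{Fur73,GL16}, passes to the smallest dimension carrying mass and exploits the harmonicity of the mass of a set under pull-back. We carry this idea over to analytic sets and nonlinear maps. We then apply the resulting zero-one law to the sets on which a plurisubharmonic function has a logarithmic pole.

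\subsection{Idea of the proof of strong extremality}
The non-divergence argument of \cite{KM98} does not require Euclidean balls, as Kleinbock and Tomanov \cite{KT07} observed, and we run it on the tree of words. What it needs there is a bound on the probability that $|\ell\circ f_w|$ is much smaller than its supremum on $K$. For affine maps $f_i$, the functions $\ell\circ f_w$ stay in a space of finite dimension. For nonlinear maps they do not, and we see no reason for them to form a compact family after normalization.

We measure their complexity by the drop of $\sup\log|\ell|$ between complex neighborhoods of two successive cylinders. The three circles theorem shows that this drop is $O(|w|^{1-1/b})$ for some $b>1$. After division by this quantity, the normalized functions $\log|\ell\circ f_w|$ lie in a relatively compact family $\UU(1)$ of plurisubharmonic functions. It is therefore enough to show that
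\begin{align}\label{eq-intro-moment}
\sup_{u\in\UU(1)}\int|u|^A\,d\nu<\infty\quad\text{for every }A\geq1.
\end{align}
If the drops of $u$ along a sequence $\omega$ stay above $\ee$, the Lelong number of $u$ at $\pi(\omega)$ is at least $\ee/b$. By Siu's theorem \cite{Siu74} such points lie in a proper analytic set, which the zero-one law shows to be null. A small drop thus occurs in bounded time with high probability. Renormalizing at that time gives a contraction, from which \eqref{eq-intro-moment} follows. Combining Siu's theorem with an invariance property is a familiar device in complex dynamics, see for instance \cite{DS08}.

\section{Main results}

We shall use the following conditions.

\begin{conditionA}[Analytic contraction]
The maps $f_i$ are real analytic on $U$ and have Lipschitz constants less than $1$.
\end{conditionA}

\begin{conditionA}[Invertibility]
The derivative $f_i'(x)$ is invertible for all $i\in I$ and $x\in K$.
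\end{conditionA}

\begin{conditionA}[Non-degenerate weights]
There is $c>0$ such that $\PP[wi]\geq c\,\PP[w]$ for every word $w$, possibly empty, and every $i\in I$.
\end{conditionA}

Condition \textbf{A3} holds for Bernoulli measures with positive weights and for Gibbs measures of H\"older potentials. It also holds when $\PP[w]$ is comparable to $e^{-P|w|}\|A_{w_1}\cdots A_{w_{|w|}}\|^s$ for invertible matrices $A_i$. Shift invariance is not required. Our first result is the counterpart of the zero-one law of \cite{GQX22}.

\begin{theorem}\label{th-zero-one}
Assume \textbf{A1}--\textbf{A3} and let $\phi:U\to\R$ be real analytic. There is $k\geq1$ such that, for every word $w$ of length $k$, the probability $\PP(\phi\circ\pi=0\mid[w])$ is $0$ or $1$. It equals $1$ only if $\phi$ vanishes on $K_w$.
\end{theorem}

On an affine subspace $\mathcal A\subset\R^m$ the two exponents are constant Lebesgue almost everywhere; see Kleinbock \cite{Kle08} for $\beta$, and Section \ref{sec-extremal} for both. We denote these constants by $\beta(\mathcal A)$ and $\beta^\times(\mathcal A)$. Kleinbock \cite{Kle03,Kle08} showed that nondegenerate submanifolds and friendly measures inherit the Diophantine properties of their affine hull. Our main result is that the same happens for every analytic system.

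\begin{theorem}\label{th-main}
Assume \textbf{A1}--\textbf{A3} and let $F:U\to\R^m$ be real analytic. There is $k\geq1$ with the following property. If $|w|=k$ and $\mathcal A$ is the affine hull of $F(K_w)$, then for $\PP$-almost every $\omega\in[w]$,
$$
\beta\big(F(\pi(\omega))\big)=\beta(\mathcal A),\qquad \beta^\times\big(F(\pi(\omega))\big)=\beta^\times(\mathcal A).
$$
\end{theorem}

\begin{corollary}\label{cor-main}
In the setting of Theorem \ref{th-main}, the measure $F_*\nu$ vanishes on all affine hyperplanes if and only if no set $F(K_w)$ lies in one. In this case $F_*\nu$ is strongly extremal.
\end{corollary}

\begin{proof}
Every $[w]$ has positive probability, so the equivalence follows from Theorem \ref{th-zero-one} applied to $\ell\circ F$, with $\ell$ affine. For the last claim use Theorem \ref{th-main} and $\beta^\times(\R^m)=1$.
\end{proof}

\begin{corollary}\label{cor-affine}
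Almost every point for a self-affine measure has the exponents of the affine hull of its support. In particular, a self-affine measure which is not supported by a hyperplane is strongly extremal.
\end{corollary}

\begin{proof}
The affine hull of $K_w$ is contained in that of $K$ and has the same dimension, so the two coincide. Apply Theorem \ref{th-main} with $F$ the identity.
\end{proof}

Corollary \ref{cor-main} becomes false if the maps $f_i$ are only of class $C^\infty$.

\begin{example}
Let $\mathsf C$ be the middle-third Cantor set. Let $\mathcal E$ be the closure in $C^\infty([-1,2])$ of the space of functions which are affine near each point of $\mathsf C$. For $h\in\mathcal E$, let $\nu_h$ be the image of the Cantor measure under $x\mapsto(x,h(x))$. For $j\geq1$, let $O_j$ be the set of $h\in\mathcal E$ such that
\begin{itemize}
\item every line has $\nu_h$-measure less than $1/j$;
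\item for every $y\in\supp\nu_h$ there are $p\in\Z$ and $q\in\Z^2$ with $|q|\geq j$ and $|p+\langle q,y\rangle|<|q|^{-j}$.
\end{itemize}
By compactness of $\mathsf C$, and of the set of lines meeting a closed ball, $O_j$ is open. It is also dense. Indeed, a function which is affine near each point of $\mathsf C$ is affine near each of the $2^n$ intervals of generation $n$, for all large $n$. An arbitrarily small perturbation gives these affine pieces rational coefficients and distinct slopes, and the perturbed function is in $O_j$ if $2^n>j$.

By Baire's theorem there is $h\in\bigcap_jO_j$ with $|h'|\leq1/10$. Conjugate the maps $(x,t)\mapsto((x+2i)/3,t/3)$, $i=0,1$, by $(x,t)\mapsto(x,t+h(x))$. This gives two $C^\infty$ contractions of $(-1,2)\times\R$ satisfying \textbf{A2}, whose uniform Bernoulli measure is $\nu_h$. It vanishes on all lines, and yet $\beta=\infty$ on its whole support.
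\end{example}

We derive Theorem \ref{th-main} from a non-divergence estimate for arbitrary analytic families of lattices. Let $N\geq2$. For $h\in GL(N,\R)$ set $\delta(h)=\min\{|hz|:z\in\Z^N\setminus\{0\}\}$. Let $\mathscr P$ be the set of nonzero subgroups $\Delta\subset\Z^N$ with $\Delta=\R\Delta\cap\Z^N$. If $z_1,\ldots,z_r$ is a basis of $\Delta$, we write $h\Delta=hz_1\wedge\cdots\wedge hz_r$, which is defined up to sign. For a nonempty compact set $E\subset GL(N,\R)$ put
$$
\rho(g,E)=\inf_{\Delta\in\mathscr P}\ \sup_{h\in E}|gh\Delta|^{1/\rk\Delta}>0.
$$
Minkowski's theorem gives
\begin{align}\label{eq-Minkowski}
\delta(gh)\leq\sqrt N\,\rho(g,E),\qquad h\in E.
\end{align}

\begin{theorem}\label{th-nondiv}
Assume \textbf{A1}--\textbf{A3} and let $\Lambda:U\to GL(N,\R)$ be real analytic. There are $k\geq1$ and $\gamma\in(0,1)$ with the following property. For every $A\geq1$ there is $C_A$ such that, whenever $|w|=k$, $T\geq1$ and $g\in GL(N,\R)$ satisfies $\|g\|\|g^{-1}\|\leq e^T$,
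$$
\PP\Big(\delta\big(g\Lambda(\pi(\omega))\big)<e^{-T^\gamma}\rho\big(g,\Lambda(K_w)\big)\ \Big|\ [w]\Big)\leq C_AT^{-A}.
$$
\end{theorem}

For the volume on a manifold, estimates of this kind are due to \cite{KM98,Kle08}; see also Breuillard and de Saxc\'e \cite{BS24}.

A Furstenberg measure is generated by maps which contract only on average, so Theorem \ref{th-main} does not cover it. Since these maps are projective, the last step of our argument can be applied directly. We regard $\nu_\mu$ as a measure on $\R^m$ through the chart $y\mapsto\R(1,y)$.

\begin{theorem}\label{th-Furstenberg}
Let $\mu$ be a probability on $GL(m+1,\R)$ whose support generates a strongly irreducible semigroup containing a proximal matrix. Assume that $\max(\|h\|,\|h^{-1}\|)^\ee$ is $\mu$-integrable for some $\ee>0$. Then $\nu_\mu$ is strongly extremal.
\end{theorem}

All these results concern exponents. We make no claim about a Khintchine dichotomy for non-conformal measures.

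\section{Properties of the attractor}\label{sec-attractor}

In Sections \ref{sec-attractor}--\ref{sec-nondiv} we assume \textbf{A1}--\textbf{A3}. If $K$ is finite, long cylinders are single points and Theorems \ref{th-zero-one} and \ref{th-nondiv} are immediate. So we suppose that $K$ is infinite. We refer to \cite{Chi89} for analytic sets and to \cite{Hor94} for plurisubharmonic functions.

\subsection{The analytic hull}
Let $B(x,r)$ denote the open ball in $\mathbb C^d$. For small $r_0>0$, the maps $f_i$ extend holomorphically to $\Omega=\bigcup_{x\in K}B(x,r_0)$, with invertible derivatives whose norms are bounded by a constant less than $1$. Each $f_w$ is then a local biholomorphism of $\Omega$ into itself.

By a \emph{local analytic set} we mean a closed complex analytic subset of an open subset of $\mathbb C^d$. Let $d_0$ be the least dimension of a local analytic set containing $K$. As $K$ is infinite, $d_0\geq1$. If $K_w\subset Z$, then $K\subset f_w^{-1}(Z)$. Hence
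\begin{align}\label{eq-minimal}
\text{no cylinder lies in a local analytic set of dimension less than }d_0.
\end{align}
Note also that every nonempty relatively open subset of $K$ contains a cylinder.

\begin{lemma}\label{lem-hull}
There is a locally closed complex submanifold $X\subset\Omega$ of pure dimension $d_0$ containing $K$. Each $f_i$ maps a neighborhood of $K$ in $X$ into $X$.
\end{lemma}

\begin{proof}
Let $Z\supset K$ be a local analytic set of dimension $d_0$. The points at which $Z$ is not a manifold of dimension $d_0$ form a closed analytic subset $Z'$ of $Z$ of smaller dimension. So $K\not\subset Z'$, and $K_w\subset Z\setminus Z'$ for some $w$. Take $X=f_w^{-1}(Z\setminus Z')$.

Let $V$ be a small connected neighborhood in $X$ of a point of $K$. Then $V\cap f_i^{-1}(X)$ is a closed analytic subset of $V$ containing a cylinder. By \eqref{eq-minimal} it has dimension $d_0$, so it equals $V$.
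\end{proof}

For $x\in K$, the orthogonal projection of $z-x$ onto the tangent space $T_xX$ is a chart of $X$ near $x$. Let $D(x,r)\subset X$ be the set corresponding in this chart to the open ball of radius $r$ centered at $0$. By compactness it is defined for all small $r$, and uniformly in $x\in K$, as $r\to0$,
\begin{align}\label{eq-discs}
X\cap B(x,r)\subset D(x,r)\subset B\big(x,(1+o(1))r\big).
\end{align}
By Lemma \ref{lem-hull} and \textbf{A2}, each $f_i$ is a local biholomorphism of $X$ near $K$. The inverse function theorem and \eqref{eq-discs} give $0<\theta<\lambda<1$ and $R>0$ such that
\begin{align}\label{eq-onestep}
D(f_i(x),\theta r)\subset f_i(D(x,r))\subset D(f_i(x),\lambda r),\qquad x\in K,\ r\leq R.
\end{align}
Set $\XX=\bigcup_{x\in K}D(x,R)$, so that $f_w(\XX)$ is an open subset of $\XX$ for every $w$.

Fix a finite dimensional space $\mathcal L$ of real analytic functions on $U$. We take $R$ so small that its elements extend to bounded holomorphic functions on $\XX$. By \eqref{eq-onestep}, the diameter of $f_w(\XX)$ tends to $0$ as $|w|\to\infty$. Choose $k_0$ such that it is less than $R/e$ when $|w|=k_0$.

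\emph{Until the end of Section \ref{sec-nondiv} we replace the alphabet $I$ by $I^{k_0}$, and $c$ by $c^{k_0}$.} This preserves $K$, $\nu$ and \textbf{A1}--\textbf{A3}. By \eqref{eq-discs} and \eqref{eq-onestep} there is now $b\geq2$ such that, for every nonempty word $w$ and every $y\in K_w$,
\begin{align}\label{eq-sandwich}
D\big(y,e^{-b|w|}R\big)\subset f_w(\XX)\subset f_{w_1}(\XX)\subset D\big(y,e^{-1}R\big).
\end{align}
In particular, each $f_i(\XX)$ is relatively compact in a single connected component of $\XX$, and each component contains some $f_i(\XX)$.

\subsection{A three circles inequality along cylinders}
We call a function $u$ on $\XX$ \emph{admissible} if it is plurisubharmonic, bounded above, and not identically $-\infty$ on any component. Then $u\circ f_w$ is admissible as well. We define the finite numbers
$$
M_w(u)=\sup_{f_w(\XX)}u,\qquad \partial_w(u)=M_{w^-}(u)-M_w(u)\geq0,
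$$
the second one for nonempty $w$, and call $\partial_w(u)$ the \emph{drop} at $w$. Note that $M_v(u\circ f_w)=M_{wv}(u)$.

\begin{lemma}\label{lem-three}
If $u$ is admissible and $|w|=n\geq1$, then
\begin{align}
M_\emptyset(u)-M_w(u)&\leq bn\,\partial_{w_1}(u),\label{eq-three}\\
\partial_w(u)&\leq 2b\,n^{1-1/b}\,\partial_{w_1}(u).\label{eq-sublinear}
\end{align}
\end{lemma}

\begin{proof}
Fix $y\in K_w$ and let $S(t)$ be the supremum of $u$ on $D(y,e^{-t}R)$. By the three circles theorem, $S$ is convex on $[0,\infty)$. Together with \eqref{eq-sandwich} this gives
\begin{align}\label{eq-convex}
M_w(u)\geq S(bn)\geq bn\,S(1)-(bn-1)S(0)\geq bn\,M_{w_1}(u)-(bn-1)M_\emptyset(u),
\end{align}
which is \eqref{eq-three}.

For $0\leq j\leq n$ put $T_j=M_{w_1\ldots w_{n-j}}(u)-M_w(u)$. For $j\geq1$, apply \eqref{eq-three} to $u\circ f_{w_1\ldots w_{n-j}}$ and the last $j$ letters of $w$. We get $T_j\leq bj(T_j-T_{j-1})$, that is, $T_{j-1}\leq(1-\frac1{bj})T_j$. Hence
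$$
\partial_w(u)=T_1\leq T_n\exp\Big(-\frac1b\sum_{j=2}^n\frac1j\Big)\leq 2n^{-1/b}\,T_n,
$$
and $T_n\leq bn\,\partial_{w_1}(u)$ by \eqref{eq-three}.
\end{proof}

For $t>0$ let $\UU(t)$ be the set of admissible $u\leq0$ with $M_i(u)\geq-t$ for all $i\in I$. Clearly $\UU(t)=t\,\UU(1)$. By \eqref{eq-convex}, for nonempty $w$,
\begin{align}\label{eq-linear}
u\in\UU(1)\ \Longrightarrow\ M_w(u)\geq-b|w|.
\end{align}
Applying \eqref{eq-three} to $u\circ f_{w^-}$ and words of length two, we get, for admissible $u$,
\begin{align}\label{eq-renorm}
\partial_w(u)\leq t\ \Longrightarrow\ u\circ f_w-M_w(u)\in\UU(2bt).
\end{align}

\section{Proof of Theorem \ref{th-zero-one}}

Let $\mathcal M$ be the set of all probabilities on $I^{\N^*}$ satisfying \textbf{A3} with the given $c$. It is compact in the weak-$*$ topology. If $\PP\in\mathcal M$, the conditional law $\PP^w$ defined by $\PP^w[v]=\PP[wv]/\PP[w]$ is again in $\mathcal M$, and $\PP^w[v]\geq c^{|v|}$. The theorem will follow from the next statement.

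\begin{proposition}\label{prop-zero}
Let $Z$ be a closed analytic subset of $\XX$ of dimension less than $d_0$. Then $\pi_*\PP(Z)=0$ for every $\PP\in\mathcal M$.
\end{proposition}

\begin{proof}
\textit{Step 1.} Suppose first that $Z=\{\phi=0\}$, where $\phi$ is holomorphic on $\XX$ and $u=\log|\phi|$ is admissible. The function
$$
h(w)=\PP(\phi\circ\pi=0\mid[w])=\PP^w(\phi\circ f_w\circ\pi=0)
$$
is harmonic on the tree of words: $h(w)=\sum_i\PP^w[i]\,h(wi)$. Assume that $h(\emptyset)>0$. By the martingale convergence theorem there is a sequence $\omega$ with $h(\omega|n)\to1$. We show that the extreme value $1$ is attained by a limit of the pull-backs of $Z$.

By \eqref{eq-three}, the sum of the first $n$ drops of $u$ along $\omega$ is at most $bn\,\partial_{\omega_1}(u)$. So $\partial_{\omega|n}(u)\leq t:=b\,\partial_{\omega_1}(u)+1$ for infinitely many $n$. For these $n$ set
$$
\phi_n=e^{-M_{\omega|n}(u)}\,\phi\circ f_{\omega|n}.
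$$
By \eqref{eq-renorm}, $|\phi_n|\leq1$ on $\XX$ and $\sup_{f_i(\XX)}|\phi_n|\geq e^{-2bt}$ for all $i$. By Montel's theorem, a subsequence converges locally uniformly to a holomorphic function $\phi_\infty$. By the remark following \eqref{eq-sandwich}, this limit vanishes identically on no component of $\XX$.

Fix a word $v$. As soon as $h(\omega|n)>1-c^{|v|}$, the function $\phi_n$ has a zero in $K_v$. Hence $\phi_\infty$ has a zero in every cylinder, and so vanishes on $K$. Its zero set has dimension less than $d_0$, which contradicts the definition of $d_0$. Thus $h(\emptyset)=0$.

\textit{Step 2.} In general, each point of $K$ has a connected neighborhood in $\XX$ carrying a bounded holomorphic function $\phi\not\equiv0$ which vanishes on $Z$. For $n$ large, every set $f_w(\XX)$ with $|w|=n$ lies in one of these neighborhoods. Step 1, applied to $\phi\circ f_w$ and $\PP^w$, gives $\PP(\pi(\omega)\in Z\mid[w])=0$. Summing over $w$ completes the proof.
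\end{proof}

\begin{proof}[Proof of Theorem \ref{th-zero-one}]
Take $\mathcal L=\R\phi$ and $k=k_0$, so that $w$ is a letter $i$ of the new alphabet. If $\phi$ vanishes on the component of $\XX$ containing $f_i(\XX)$, it vanishes on $K_i$. Otherwise the zero set of $\phi\circ f_i$ in $\XX$ has dimension less than $d_0$, and Proposition \ref{prop-zero} applied to $\PP^i$ shows that the probability is $0$.
\end{proof}

\section{A quantitative form of the zero-one law}

\subsection{Integrability of plurisubharmonic functions}
We use two classical results. First, consider a sequence of non-positive plurisubharmonic functions on a connected complex manifold. Either it tends to $-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function \cite[Theorem 3.2.12]{Hor94}. Second, define the Lelong number of an admissible function $u$ at $x$ by
$$
\lim_{r\to0}\frac{1}{\log r}\sup_{|z-x|<r}u(z),
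$$
computed in any chart. Siu's theorem \cite{Siu74} states that, for $a>0$, the points where this number is at least $a$ form a closed analytic subset of $\XX$. Since $u=-\infty$ on this subset, its dimension is less than $d_0$.

\begin{lemma}\label{lem-drift}
For every $\ee>0$ there is $L\geq1$ such that, for all $u\in\UU(1)$ and $\PP\in\mathcal M$,
$$
\PP\big(\partial_{\omega|n}(u)>\ee\ \text{ for all }1\leq n\leq L\big)\leq\ee.
$$
\end{lemma}

\begin{proof}
Otherwise there are $u_L\in\UU(1)$ and $\PP_L\in\mathcal M$, $L\geq1$, for which the above event $E_L$ has $\PP_L(E_L)>\ee$. As $M_i(u_L)\geq-1$ for all $i$, no subsequence of $(u_L)$ tends to $-\infty$ locally uniformly on a component of $\XX$. Along a subsequence we thus have $\PP_L\to\PP\in\mathcal M$ and $u_L\to u$ in $L^1_{\rm loc}$, with $u$ admissible.

Fix $n\geq1$ and let $\mathcal W_n$ be the set of words $w$ of length $n$ with $M_w(u)\leq-\ee n$. If $u_L\leq-\ee n$ on the open set $f_w(\XX)$ for infinitely many $L$ in our subsequence, then $u\leq-\ee n$ there almost everywhere, hence everywhere by the sub-mean inequality. On $E_L$, with $L\geq n$, we have $M_{\omega|n}(u_L)\leq-\ee n$. Therefore $E_L\subset\{\omega|n\in\mathcal W_n\}$ for large $L$, and in the limit $\PP(\omega|n\in\mathcal W_n)\geq\ee$.

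With probability at least $\ee$ we thus have $\omega|n\in\mathcal W_n$ for infinitely many $n$. For such $\omega$ and $n$, \eqref{eq-sandwich} gives $u\leq-\ee n$ on $D(\pi(\omega),e^{-bn}R)$. So the Lelong number of $u$ at $\pi(\omega)$ is at least $\ee/b$. By Siu's theorem this contradicts Proposition \ref{prop-zero}.
\end{proof}

\begin{proposition}\label{prop-moment}
For every $A\geq1$, the integrals $\int|u\circ\pi|^A\,d\PP$ are bounded uniformly in $u\in\UU(1)$ and $\PP\in\mathcal M$.
\end{proposition}

\begin{proof}
Choose $\ee>0$ with $(2b\ee)^A+\ee(4b^2)^A\leq2^{-A}$, and let $L$ be given by Lemma \ref{lem-drift}. For $n\geq1$ let $B_n$ be the supremum, over $u\in\UU(1)$ and $\PP\in\mathcal M$, of the $L^A(\PP)$ norm of $\omega\mapsto M_{\omega|n}(u)$. It is finite by \eqref{eq-linear}.

Fix $u$ and $\PP$. We define a stopping time $\tau$ and a number $\Theta$ determined by $\omega|\tau$. If $\partial_{\omega|j}(u)\leq\ee$ for some $j\leq L$, let $\tau$ be the first such $j$ and put $\Theta=2b\ee$. Otherwise let $\tau$ be the first $j\in(L,2L]$ with $\partial_{\omega|j}(u)\leq2b$, and put $\Theta=4b^2$. Such a $j$ exists because, by \eqref{eq-linear}, the first $2L$ drops have sum at most $2bL$. Lemma \ref{lem-drift} gives $\mathbb E\,\Theta^A\leq2^{-A}$.

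By \eqref{eq-renorm} and \eqref{eq-linear},
$$
u\circ f_{\omega|\tau}=M_{\omega|\tau}(u)+\Theta u',\qquad u'\in\UU(1),\qquad |M_{\omega|\tau}(u)|\leq2bL.
$$
Let $\omega'$ be $\omega$ with its first $\tau$ letters removed. Given $\omega|\tau$, the function $u'$ is fixed and the law of $\omega'$ belongs to $\mathcal M$. Moreover,
$$
|M_{\omega|n}(u)|\leq|M_{\omega|(\tau+n)}(u)|\leq2bL+\Theta\,|M_{\omega'|n}(u')|.
$$
Taking $L^A$ norms and then the supremum yields $B_n\leq2bL+B_n/2$, so $B_n\leq4bL$. By upper semicontinuity, $M_{\omega|n}(u)$ decreases to $u(\pi(\omega))$. Monotone convergence completes the proof.
\end{proof}

\subsection{Small values on cylinders}
Write $\|\phi\|_w=\sup_{K_w}|\phi|$. The next estimate takes the place of \eqref{eq-friendly}.

\begin{proposition}\label{prop-good}
For every $A\geq1$ there is $C_A$ such that, whenever $|w|\geq2$, $s>0$, and $\phi\in\mathcal L$ satisfies $\|\phi\|_w>0$,
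$$
\PP\big(|\phi(\pi(\omega))|\leq e^{-s}\|\phi\|_w\ \big|\ [w]\big)\leq C_A\Big(\frac{|w|^{1-1/b}}{s}\Big)^A.
$$
\end{proposition}

\begin{proof}
For $i,j\in I$, the sets $f_{ij}(\XX)\subset f_i(\XX)$ are nonempty open subsets of one component of $\XX$. So the suprema of $|\phi|$ on them are two seminorms on $\mathcal L$ with the same kernel. They are equivalent because $\mathcal L$ has finite dimension.

It follows that $u=\log|\phi\circ f_{w_1}|$ is admissible and that $\partial_{w_2}(u)\leq C$, with $C>0$ depending only on $\mathcal L$. Apply \eqref{eq-sublinear} and \eqref{eq-renorm} to $u$ and the word $w_2\ldots w_{|w|}$. We find
$$
\log|\phi\circ f_w|-\log\sup_{f_w(\XX)}|\phi|\ \in\ \UU\big(4b^2C\,|w|^{1-1/b}\big).
$$
Since $\sup_{f_w(\XX)}|\phi|\geq\|\phi\|_w$, the claim follows from Markov's inequality and Proposition \ref{prop-moment} for the measure $\PP^w$.
\end{proof}

\section{Proof of Theorem \ref{th-nondiv}}\label{sec-nondiv}

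A \emph{chain} is a subset of $\mathscr P$ which is totally ordered by inclusion. It has at most $N$ elements. The following lemma is the combinatorial core of \cite{KM98}.

\begin{lemma}\label{lem-chain}
Let $h\in GL(N,\R)$, $0<\eta\leq1$ and $\mathcal S\subset\mathscr P$. Let $\mathcal C$ be maximal among the chains contained in $\mathcal S$. Assume that $\eta\leq|h\Delta|\leq\eta^{-1}$ for $\Delta\in\mathcal C$, and that $|h\Delta|\geq\eta$ for $\Delta\in\mathscr P\setminus\mathcal S$. Then $\delta(h)\geq\eta^2$.
\end{lemma}

\begin{proof}
Let $z\in\Z^N\setminus\{0\}$. Let $\Delta$ be the largest element of $\mathcal C\cup\{\{0\}\}$ not containing $z$, and put $\Delta'=(\R\Delta+\R z)\cap\Z^N$. Then $\mathcal C\cup\{\Delta'\}$ is a chain. By maximality, $\Delta'\in\mathcal C$ or $\Delta'\notin\mathcal S$. With the convention $|h\{0\}|=1$, we get $\eta\leq|h\Delta'|\leq|h\Delta|\,|hz|\leq\eta^{-1}|hz|$.
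\end{proof}

\begin{proof}[Proof of Theorem \ref{th-nondiv}]
Let $\mathcal L$ be spanned by the minors of $\Lambda$, and take $k=2k_0$, so that $|w|=2$ in the new alphabet. Put $\gamma=1-\frac1{2b}$ and $\eta=e^{-T^\gamma/2}$. We may suppose that $T$ is large and, after multiplying $g$ by a scalar, that $\rho(g,\Lambda(K_w))=1$. Set $\psi_\Delta(x)=|g\Lambda(x)\Delta|$.

\textit{Step 1.} For each word $v$ beginning with $w$, let
$$
\mathcal S(v)=\Big\{\Delta\in\mathscr P:\ \sup_{K_v}\psi_\Delta<1\Big\}.
$$
Then $\mathcal S(w)=\emptyset$, and $\mathcal S(v^-)\subset\mathcal S(v)$ for $v\neq w$. Starting from $\mathcal C(w)=\emptyset$, choose inductively a maximal chain $\mathcal C(v)$ in $\mathcal S(v)$ containing $\mathcal C(v^-)$.

Let $\Delta\in\mathcal C(v)\setminus\mathcal C(v^-)$. By maximality of $\mathcal C(v^-)$ we have $\Delta\notin\mathcal S(v^-)$. So some coordinate $\phi\in\mathcal L$ of $x\mapsto g\Lambda(x)\Delta$ satisfies $\|\phi\|_{v^-}\geq e^{-N}$. By \textbf{A3} and Proposition \ref{prop-good}, for every $A'\geq1$,
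\begin{align}\label{eq-new}
\PP\big(\psi_\Delta(\pi(\omega))<\eta\mid[v]\big)\leq c^{-1}\PP\big(|\phi(\pi(\omega))|<\eta\mid[v^-]\big)\leq c^{-1}C_{A'}\Big(\frac{|v|^{1-1/b}}{T^\gamma/2-N}\Big)^{A'}.
\end{align}

\textit{Step 2.} The map $\Lambda$ is Lipschitz on $K$, and the diameters of cylinders decay exponentially. So there is a constant $C_1$ such that, with $n=\lceil C_1T\rceil$, whenever $x$ and $x'$ lie in a common cylinder of length $n$,
$$
\|g\Lambda(x')\Lambda(x)^{-1}g^{-1}\|\leq1+Ce^T|x-x'|\leq2^{1/N}.
$$
Then $\psi_\Delta(x')\leq2\psi_\Delta(x)$ for every $\Delta$. Hence $\psi_\Delta(\pi(\omega))\geq1/2\geq\eta$ for $\Delta\notin\mathcal S(\omega|n)$, while $\psi_\Delta(\pi(\omega))<1$ for $\Delta\in\mathcal C(\omega|n)$.

By Lemma \ref{lem-chain}, the inequality $\delta(g\Lambda(\pi(\omega)))<\eta^2$ forces $\psi_\Delta(\pi(\omega))<\eta$ for some $\Delta\in\mathcal C(\omega|n)$. Now
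$$
\sum_{2<|v|\leq n}\PP([v]\mid[w])\ \mathrm{card}\big(\mathcal C(v)\setminus\mathcal C(v^-)\big)=\mathbb E\big(\mathrm{card}\,\mathcal C(\omega|n)\mid[w]\big)\leq N,
$$
the sum being over words beginning with $w$. By \eqref{eq-new}, the probability to be estimated is therefore $O(T^{-A'/(2b)})$. It remains to take $A'=2bA$.
\end{proof}

\section{Proof of the extremality theorems}\label{sec-extremal}

\subsection{Auxiliary results}
Let $N=m+1$. For $y\in\R^m$ and $\mathbf t=(t_0,\ldots,t_m)\in\N^{N}$ define elements of $GL(N,\R)$ by
$$
H_y(p,q)=(p+\langle q,y\rangle,q),\qquad g_{\mathbf t}=\mathrm{diag}(e^{t_0},e^{-t_1},\ldots,e^{-t_m}).
$$
We need the following form of the Dani correspondence.

\begin{lemma}\label{lem-Dani}
Assume that $\log\delta(g_{\mathbf t}H_{y'})\leq\log\delta(g_{\mathbf t}H_y)+o(|\mathbf t|)$ as $|\mathbf t|\to\infty$. Then $\beta(y')\geq\beta(y)$ and $\beta^\times(y')\geq\beta^\times(y)$.
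\end{lemma}

\begin{proof}
Let $0<v<\beta^\times(y)$. Let $(p,q)$ run through solutions of the second inequality in \eqref{eq-exponents}, with $Q=\Pi(q)\to\infty$. Put $t_0=\lfloor v\log Q\rfloor$ and $t_j=\lceil\log\max(1,|q_j|)\rceil$. Then $|\mathbf t|\asymp\log Q$ and $\delta(g_{\mathbf t}H_y)\leq\sqrt N$. By assumption there is a nonzero integer vector $(p',q')$ with
$$
|p'+\langle q',y'\rangle|\leq Q^{-v+o(1)},\qquad \Pi(q')\leq Q^{1+o(1)}.
$$
For large $Q$ this forces $q'\neq0$. If infinitely many distinct vectors $(p',q')$ occur, then $\beta^\times(y')\geq v$. Otherwise one of them satisfies $p'+\langle q',y'\rangle=0$, and its multiples show that $\beta^\times(y')=\infty$.

For $\beta$, take instead $Q=|q|^m$ and $t_j=\lceil\log|q|\rceil$ for $1\leq j\leq m$. The same argument applies with $|q'|^m$ in place of $\Pi(q')$.
\end{proof}

For a nonempty compact set $E\subset\R^m$ put $r_E(\mathbf t)=\log\rho(g_{\mathbf t},\{H_y:y\in E\})$. The image of $H_y-\mathrm{Id}$ lies in a fixed line, so $y\mapsto gH_y\Delta$ is an affine map for all $g$ and $\Delta$. If $E$ and $E'$ have the same affine hull, every point of one is an affine combination, with bounded coefficients, of $N$ points of the other. In that case
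\begin{align}\label{eq-hull}
r_E-r_{E'}\ \text{ is bounded on }\N^N.
\end{align}

\subsection{Proof of Theorem \ref{th-main}}
Apply Theorem \ref{th-nondiv} to $\Lambda(x)=H_{F(x)}$. Let $|w|=k$, $E=F(K_w)$, and let $\mathcal A$ be the affine hull of $E$. We may suppose that $a=\dim\mathcal A\geq1$. Take $g=g_{\mathbf t}$, $T=2|\mathbf t|+1$ and $A=N+1$. The resulting bounds are summable over $\mathbf t\in\N^N$. By the Borel--Cantelli lemma and \eqref{eq-Minkowski},
\begin{align}\label{eq-asympt}
\log\delta(g_{\mathbf t}H_y)=r_E(\mathbf t)+o(|\mathbf t|)
\end{align}
for $y=F(\pi(\omega))$ and almost every $\omega\in[w]$.

Lebesgue measure on $[0,1]^a$ is the uniform Bernoulli measure of the dyadic system. We apply the same reasoning to this system, with an arbitrary affine bijection $\R^a\to\mathcal A$ in place of $F$. The image of each dyadic cube has affine hull $\mathcal A$. In view of \eqref{eq-hull}, the relation \eqref{eq-asympt} thus also holds for Lebesgue almost every $y\in\mathcal A$. By Lemma \ref{lem-Dani}, all points satisfying \eqref{eq-asympt} have the same two exponents. This shows that $\beta(\mathcal A)$ and $\beta^\times(\mathcal A)$ are well defined, and proves the theorem. \qed

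\subsection{Proof of Theorem \ref{th-Furstenberg}}
Let $h_1,h_2,\ldots$ be independent with law $\mu$, and put $W_j=h_1\cdots h_j$, $W_0=\mathrm{Id}$. There are $C,\alpha>0$ such that, for all $\eta>0$, $n\geq1$ and every nonzero linear map $L$ from $\R^N$ to a Euclidean space,
\begin{gather}
\nu_\mu\big(\{\R\xi:\ |L\xi|\leq\eta\|L\||\xi|\}\big)\leq C\eta^\alpha,\qquad \mu\big(\|h\|\|h^{-1}\|\geq\eta^{-1}\big)\leq C\eta^\alpha,\label{eq-regular}\\
\mathrm{Pr}\big(\|{\wedge^2}W_n\|\geq e^{-\alpha n}\|W_n\|^2\big)\leq Ce^{-\alpha n}.\label{eq-gap}
\end{gather}
For linear forms, the first bound is Guivarc'h's regularity theorem \cite{Gui90}, \cite[Chapter 14]{BQ16}. It extends to $L$ because $|L\xi|\geq|\ell(\xi)|$ for a linear form $\ell$ of norm $\|L\|$. The second bound is Markov's inequality. The third follows from the simplicity of the top Lyapunov exponent and the large deviation estimates for norms, see \cite{BL85,BQ16}.

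Let $\|g\|\|g^{-1}\|\leq e^T$ with $T$ large, and put $\eta=e^{-\sqrt T}$, $n=\lceil(N+1)T/\alpha\rceil$ and $E=[0,1]^m$. We claim that, outside a set of $y$ of $\nu_\mu$-measure $O(T\eta^\alpha)$,
\begin{align}\label{eq-claim}
\delta(gH_y)\geq N^{-1/2}\eta^4\,\rho\big(g,\{H_{y'}:y'\in E\}\big).
\end{align}
For $\Delta\in\mathscr P$, let $L_\Delta$ be the linear map on $\R^N$ with $L_\Delta(1,y)=gH_y\Delta$. We scale $g$ so that $\inf_\Delta\|L_\Delta\|^{1/\rk\Delta}=1$. The factor $\rho$ in \eqref{eq-claim} is then at most $\sqrt N$.

Let $\xi_n$ be a unit vector, independent of the $h_j$, whose direction has law $\nu_\mu$. For $0\leq j<n$ let $\xi_j$ be the unit vector along $h_{j+1}\cdots h_n\xi_n$. Its direction has law $\nu_\mu$ and is independent of $h_1,\ldots,h_j$. Define $y$ by $\R\xi_0=\R(1,y)$. Then
\begin{align}\label{eq-psi}
\psi_\Delta:=|gH_y\Delta|=|(1,y)|\,\frac{|L_\Delta W_j\xi_j|}{|W_j\xi_j|},\qquad 0\leq j\leq n.
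\end{align}
Let $\mathcal S_j$ be the set of $\Delta$ with $\|L_\Delta W_l\|<\|W_l\|$ for some $l\leq j$, so that $\mathcal S_0=\emptyset$. Using a fixed enumeration of all chains, choose a maximal chain $\mathcal C_j$ in $\mathcal S_j$ which contains $\mathcal C_{j-1}$ and depends only on $h_1,\ldots,h_j$. By \eqref{eq-regular} and \eqref{eq-gap}, outside an event of probability $O(T\eta^\alpha)$ we have, for all $1\leq j\leq n$ and $\Delta\in\mathcal C_j\setminus\mathcal C_{j-1}$,
\begin{gather*}
|(1,y)|\leq\eta^{-1},\qquad \|h_j\|\|h_j^{-1}\|\leq\eta^{-1},\qquad \|{\wedge^2}W_n\|\leq e^{-\alpha n}\|W_n\|^2,\\
|W_j\xi_j|\geq\eta\|W_j\|,\qquad |L_\Delta W_j\xi_j|\geq\eta\|L_\Delta W_j\|.
\end{gather*}
Assume these bounds. An element $\Delta$ of $\mathcal C_j\setminus\mathcal C_{j-1}$ lies in $\mathcal S_j\setminus\mathcal S_{j-1}$. Hence $\|L_\Delta W_{j-1}\|\geq\|W_{j-1}\|$, and so $\eta\|W_j\|\leq\|L_\Delta W_j\|<\|W_j\|$. By \eqref{eq-psi}, $\eta^2\leq\psi_\Delta\leq\eta^{-2}$.

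Next let $\Delta\notin\mathcal S_n$. For a unit vector $z$, the component of $W_nz$ orthogonal to $\xi_0$ has norm $|W_nz\wedge W_n\xi_n|/|W_n\xi_n|\leq\eta^{-1}e^{-\alpha n}\|W_n\|$. Also $\|H_y^{-1}\|\leq2/\eta$, whence
$$
\|L_\Delta\|\leq C\sup_{y'\in E}|gH_{y'}\Delta|\leq C'(e^T/\eta)^N\psi_\Delta.
$$
By the choice of $n$, for large $T$,
$$
1\leq\frac{\|L_\Delta W_n\|}{\|W_n\|}\leq|L_\Delta\xi_0|+\eta^{-1}e^{-\alpha n}\|L_\Delta\|\leq2\psi_\Delta.
$$
Lemma \ref{lem-chain}, with $\eta^2$ in place of $\eta$, gives $\delta(gH_y)\geq\eta^4$. This proves \eqref{eq-claim}.

Finally fix $y'\in E$ with $\beta^\times(y')=1$. Apply \eqref{eq-claim} to $g=g_{\mathbf t}$ and $T=2|\mathbf t|+1$. By the Borel--Cantelli lemma and \eqref{eq-Minkowski}, the hypothesis of Lemma \ref{lem-Dani} holds for $\nu_\mu$-almost every $y$. Hence $\beta^\times(y)\leq\beta^\times(y')=1$. \qed

\end{document}
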